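\documentclass[english]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\R{{\mathbf R}}
\def\T{{\mathbf T}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\cJ{{\mathcal J}}
\def\cE{{\mathcal E}}
\def\cS{{\mathcal S}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\bu{{\mathbf u}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\title[1D Schr\"odinger maps]{Finite energy weak solutions to the 1-D Schr\"odinger map equation: Uniqueness, Dispersion and Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

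\begin{document}
\begin{abstract}
We study the Schr\"odinger map (Landau--Lifshitz) equation from the line or the circle into a compact K\"ahler manifold, with an anisotropy potential. We prove that weak solutions are unique among all maps with bounded energy. No energy inequality, additional integrability or approximation by smooth solutions is assumed. The main step is to show that every such solution has its energy density in $L^2$ of space-time. To this end we regularize the solution by a nonlinear average adapted to the K\"ahler structure, lift the regularized map to a wave function, and apply a Strichartz estimate which tolerates a time dependent holonomy. It follows that all finite energy weak solutions conserve the energy, and that the Cauchy problem is unconditionally globally well-posed in the energy space. In particular, a vortex filament with square integrable curvature has exactly one evolution by binormal curvature in the same class.
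\end{abstract}
\maketitle

\section{Introduction}\label{sect:intro}
The subject of this paper is the one dimensional Schr\"odinger map equation
\begin{equation}\label{eq:SM}
\d_tu=J(u)\big(D_x\d_xu-\nabla W(u)\big).
\end{equation}
The variable $x$ ranges over $\Omega$, which is either $\R$ or $\T=\R/2\pi\Z$. The unknown $u$ takes values in a compact K\"ahler manifold $M$ with complex structure $J$, the symbol $D_x$ denotes covariant differentiation along $u$, and $W\geq0$ is a smooth function on $M$. When $M$ is the unit sphere of $\R^3$, \eqref{eq:SM} is the Landau--Lifshitz equation of a ferromagnetic chain,
\begin{equation}\label{eq:LL}
\d_tu=\d_x(u\times\d_xu)-u\times\nabla W(u),
\end{equation}
and $W$ describes the anisotropy of the material. For $W=0$ this is also the equation for the tangent $u=\d_x\gamma$ of a vortex filament moving by its binormal curvature,
\begin{equation}\label{eq:BF}
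\d_t\gamma=\d_x\gamma\times\d_x^2\gamma,\qquad|\d_x\gamma|=1.
\end{equation}

Smooth solutions of \eqref{eq:SM} conserve the energy
\begin{equation}\label{eq:en}
E(u)=\int_\Omega e\,dx,\qquad e=\frac12|\d_xu|^2+W(u).
\end{equation}
The equation makes sense in distributions as soon as $E$ is bounded, see Definition \ref{def:FEWS}, and for the sphere such weak solutions have been known to exist since \cite{SSB}. To our knowledge their uniqueness has remained open, even for \eqref{eq:LL} with $W=0$; see \cite{JS,dLG,dL} for discussions of the Cauchy problem at this regularity. Our purpose is to prove it.

The problem is closely related to quantum hydrodynamics (QHD). If $\kappa$ and $\vartheta$ are the curvature and the torsion of a solution to \eqref{eq:BF}, then the density $\kappa^2$ and the velocity $2\vartheta$ solve a QHD system with negative pressure \cite{Bet}. The Hasimoto transform $\psi=\kappa e^{i\int\vartheta}$ \cite{Has} inverts the Madelung transform and leads to the cubic nonlinear Schr\"odinger (NLS) equation. However, a bound on $E$ only gives $\psi\in L^\infty_tL^2_x$, and in this space the term $|\psi|^2\psi$ is not a distribution. Indeed, unconditional uniqueness for the cubic NLS equation, in the sense of \cite{Kato}, is proved in $H^s$ for $s\geq1/6$ \cite{GKO}. Hence we cannot simply lift a weak solution and quote the NLS theory.

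We take our strategy from the analysis of the QHD system by Antonelli, Marcati and Zheng \cite{AMZ}. They lift a rough hydrodynamic state by first replacing it with states whose lifting is elementary. They also single out the bound $e\in L^2_{t,x}$ as the estimate which gives control of weak solutions, and they derive it from a higher order functional and an entropy inequality. For \eqref{eq:SM} the bound $e\in L^2_{t,x}$ says that $\psi\in L^4_{t,x}$, which is a uniqueness class for the cubic NLS equation. We will regularize, lift, and obtain this bound from the lifted equation, with no hypothesis beyond bounded energy.

Our main results are the following. In all of them the constants may depend on $M$ and $W$.

\begin{thm}[Uniqueness of finite energy weak solutions]\label{thm:uniq}
Two finite energy weak solutions $u_1,u_2$ to \eqref{eq:SM} on an interval $I\ni0$ coincide if $u_1(0)=u_2(0)$. More generally, if $E(u_1(0)),E(u_2(0))\leq E_0$ and $u_1(0)-u_2(0)\in L^2(\Omega)$, then
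\begin{equation}\label{eq:lip}
\|u_1(t)-u_2(t)\|_{L^2}\leq Ce^{C|t|}\|u_1(0)-u_2(0)\|_{L^2},\qquad t\in I,
\end{equation}
where $C=C(E_0)$.
\end{thm}

The proof rests on the next Theorem.

\begin{thm}[Dispersion and conservation of energy]\label{thm:disp}
Let $u$ be a finite energy weak solution to \eqref{eq:SM}. Then $E(u(t))$ is equal to a constant $E_0$, and on every bounded interval $I$ of existence
\begin{equation}\label{eq:eL2}
\int_I\int_\Omega e^2\,dxdt\leq C(E_0)\big(|I|^{1/2}+|I|\big).
\end{equation}
\end{thm}

Let $\cE$ be the set of maps $w\in H^1_{loc}(\Omega;M)$ with $E(w)<\infty$. We say that $w^\ell\to w$ in $\cE$ if the convergence is locally uniform and
\[
\d_xw^\ell\to\d_xw,\qquad\sqrt{W(w^\ell)}\to\sqrt{W(w)}\qquad\textrm{in }L^2(\Omega).
\]
On the circle this is the convergence of $H^1(\T;M)$.

\begin{thm}[Global existence and stability]\label{thm:glob}
For every $u_0\in\cE$ there is exactly one finite energy weak solution to \eqref{eq:SM} on $\R\times\Omega$ with $u(0)=u_0$. The map $(t,u_0)\mapsto u(t)$ is continuous from $\R\times\cE$ to $\cE$. If $\d_x^2u_0\in L^2(\Omega)$, then $\d_tu$ and $\d_x^2u$ belong to $L^\infty_{loc}(\R;L^2(\Omega))$.
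\end{thm}

\begin{cor}[Vortex filaments]\label{cor:BF}
Let $\gamma_0:\R\to\R^3$ be parametrized by arc length, with $\d_x\gamma_0$ defined on $\Omega$ and $\d_x^2\gamma_0\in L^2(\Omega)$. There is exactly one continuous weak solution to \eqref{eq:BF} such that $\gamma(0)=\gamma_0$, $\d_x\gamma$ is defined on $\R\times\Omega$ and $\d_x^2\gamma\in L^\infty_{loc}(\R;L^2(\Omega))$. It conserves $\int_\Omega\kappa^2\,dx$, and if $\Omega=\T$ a closed curve remains closed.
\end{cor}

\begin{rem}
The energy is not assumed to be small, non-increasing or continuous in time, and complete integrability is not used. We make no claim below the energy space, nor for targets which are only almost K\"ahler.
\end{rem}

Smooth solutions to \eqref{eq:SM} are well understood. For the local theory we refer to \cite{DW,McG}. Global existence was proved in \cite{CSU} for maps from $\R$ into surfaces, and in \cite{RRS} for maps from $\R$ into K\"ahler manifolds and from $\T$ into surfaces. The case of maps from $\T$ into compact K\"ahler manifolds, conjectured by Ding \cite{Ding}, was settled in \cite{WZ}. Thus for $W=0$ the last assertion of Theorem \ref{thm:glob} is a by-product for which we claim no novelty. The uniqueness theorems known to us all ask for more than bounded energy. They concern solutions with at least $H^2$ regularity \cite{McG,NSVZ,RRS,SW}, or compare a rough solution with a smooth one \cite{JS}, or hold among the solutions obtained from the frame system or as limits of smooth solutions \cite{CSU,NSVZ,dLG}. The last notion of uniqueness is also the one in \cite{IT}, where general cubic quasilinear equations are treated for small data in $H^s(\R)$, $s>1$. Low regularity Schr\"odinger maps on higher dimensional tori are studied in \cite{TZ}.

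Besides \cite{AMZ}, we use several known devices. Parallel frames go back to \cite{Has,CSU}, and the difficulty caused by their holonomy is discussed in \cite{RRS}. Our regularization modifies Karcher's center of mass \cite{Kar}, and its error is estimated in the spirit of \cite{CET}, by means of Young's dyadic sums \cite{You}. Lemma \ref{lem:zyg} extends the $L^4$ estimate of \cite{Zyg,Bou}. Strichartz estimates on time intervals depending on the frequency come from \cite{BC,BGT,KT}. Comparing two maps along the geodesics joining them is an idea of \cite{McG}, see also \cite{SW}.

The paper is organized as follows. Section \ref{sect:prel} contains the definitions and a geometric lemma. In Section \ref{sect:lift} we regularize weak solutions and lift the resulting maps. Section \ref{sect:disp} gives the dispersive estimates for the lifted equation, from which Theorem \ref{thm:disp} is deduced in Section \ref{sect:apri}. We prove Theorem \ref{thm:uniq} in Section \ref{sect:uniq}, and the remaining results in Section \ref{sect:glob}.

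\section{Notations and Preliminaries}\label{sect:prel}

Space-time norms are taken over $I\times\Omega$, where the interval $I$ is specified by the context. For compact $I$ with $0<|I|\leq1$ we set
\[
\|\Phi\|_{\cS}=\|\Phi\|_{L^\infty_tL^2_x}+|I|^{-1/8}\|\Phi\|_{L^4_{t,x}},\qquad\cN=L^1_tL^2_x+L^{4/3}_{t,x}.
\]
Functions on $\T$ are identified with periodic functions on $\R$. Constants denoted by $C$ depend only on $M$, $W$ and the energy bound $E_0$, unless we say otherwise.

The manifold $M$ has complex dimension $n$ and is isometrically embedded in $\R^d$. Let $P(p)$ be the orthogonal projection onto $T_pM$, and let $\Pi$ be the nearest point projection onto $M$. We put
\[
\cJ(p)=J(p)P(p),\qquad Z=-J\nabla W,
\]
so that $\cJ(p)$ is a skew-symmetric matrix. The curvature is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. Since $J$ is parallel, for $X,Y\in T_pM$ we have
\begin{equation}\label{eq:kahler}
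R(X,JY)=R(Y,JX),\qquad P(p)\,d\cJ_p(X)X=0.
\end{equation}
The first identity follows from $R(JX,JY)=R(X,Y)$, and the second from $D_s(J\gamma')=JD_s\gamma'$ along curves. Since $W\geq0$ is smooth, $|Z|^2\leq CW$ and $\sqrt W$ is Lipschitz.

\begin{defn}[Finite energy weak solutions]\label{def:FEWS}
A measurable map $u:I\times\Omega\to M$ is a finite energy weak solution to \eqref{eq:SM} if $u(t)\in\cE$ for a.e. $t$, the function $E(u(t))$ is essentially bounded on compact subsets of $I$, and in the sense of distributions
\begin{equation}\label{eq:weak}
\d_tu=\d_x\big(\cJ(u)\d_xu\big)-\d_x\big(\cJ(u)\big)\d_xu+Z(u).
\end{equation}
\end{defn}

For the sphere \eqref{eq:weak} is exactly \eqref{eq:LL}. Multiplication by a bounded function with derivative in $L^2$ preserves $H^1$ and $H^{-1}$, so the right hand side of \eqref{eq:weak} equals $\cJ(u)\d_x^2u+Z(u)$. If $E(u(t))\leq E_0$ a.e., then $\d_tu$ is bounded in $L^\infty_tH^{-1}_x$, because $L^1\subset H^{-1}$. After a modification on a null set of times, interpolation gives
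\begin{equation}\label{eq:holder}
\|u(t)-u(s)\|_{L^2}\leq C|t-s|^{1/2},\qquad\|u(t)-u(s)\|_{L^\infty}\leq C|t-s|^{1/4}
\end{equation}
for $|t-s|\leq1$. We always work with this continuous representative. By lower semicontinuity it satisfies $E(u(t))\leq E_0$ for every $t$.

\begin{lem}\label{lem:chain}
Let $w$ be a bounded vector valued function with $\d_xw\in L^\infty_tL^2_x$ and $\d_tw\in L^\infty_tH^{-1}_x$. Then $\d_tG(w)=DG(w)\d_tw$ for every smooth $G$.
\end{lem}
\begin{proof}
The formula holds for the mollifications $w^\eps$ of $w$ in the variable $x$. Let $\varphi$ be a test function. For a.e. $t$ we have $DG(w^\eps)\varphi\to DG(w)\varphi$ in $H^1$ and $\d_tw^\eps\to\d_tw$ in $H^{-1}$, with uniform bounds. We conclude by dominated convergence.
\end{proof}

Consequently, the chain and Leibniz rules may be applied to weak solutions in expressions which are linear in $\d_tu$ and $\d_x^2u$, with coefficients depending smoothly on $u$. In particular, for every smooth $G:M\to\R$,
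\begin{equation}\label{eq:G}
\d_tG(u)=\d_x\big[dG(J\d_xu)\big]-\nabla^2G(\d_xu,J\d_xu)+dG(Z(u)).
\end{equation}

In normal coordinates we write $O_j$ for any smooth function which vanishes to order $j$ at the origin, with bounds independent of the center of the chart. The Christoffel symbols and the complex structure at the point of coordinates $X$ satisfy
\begin{equation}\label{eq:normal}
\Gamma(X)(Y,Y')=\tfrac13\big(R(X,Y)Y'+R(X,Y')Y\big)+O_2(X)(Y,Y'),\qquad J(X)=J_0+O_2(X).
\end{equation}
We fix once and for all a smooth map $F:M\times M\to\R^d$, with $F(p,y)\in T_pM$, such that near the diagonal
\begin{equation}\label{eq:F}
F(p,\exp_pX)=X-\tfrac16R(X,JX)JX.
\end{equation}

\begin{lem}\label{lem:F}
The map $F$ has the following properties near the diagonal.
\begin{itemize}
\item[(i)] If $\xi$ and $X$ are the coordinates of $p$ and $y$ in a normal chart, then $F=X-\xi+O_3(\xi,X)$.
\item[(ii)] The Hessian of $F$ in its second argument satisfies
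\[
|\nabla_y^2F(p,y)(Y,JY)|\leq C|p-y|^2|Y|^2,\qquad Y\in T_yM.
\]
\item[(iii)] Regard $F$ as a section of the bundle over $M\times M$ with fiber $T_pM$, and let $T=\nabla F\circ(J\oplus J)-J\circ\nabla F$. Then
\[
|T|\leq C|p-y|^2,\qquad|\nabla T|+|\nabla^2F|\leq C|p-y|.
\]
\end{itemize}
\end{lem}
\begin{proof}
Since $\Gamma(0)=0$, we have $\exp_\xi V=\xi+V+O_3(\xi,V)$, which gives (i). It follows from (i) that on the diagonal $\nabla F(Y_1,Y_2)=Y_2-Y_1$ and $\nabla^2F=0$. As $J$ is parallel, $T$ and $\nabla T$ vanish there, and (iii) follows.

For (ii) we center the chart at $p$. Let $S(X,Y)=R(X,JY)$, which is symmetric by \eqref{eq:kahler}, and let $c(X)=-\frac16S(X,X)JX$, all tensors being evaluated at $p$. Then
\[
D^2c(X)(Y,Y')=-\tfrac13\big(S(Y,Y')JX+S(X,Y)JY'+S(X,Y')JY\big).
\]
Take $Y'=JY$. Since $S(Y,JY)=0$ and $S(X,JY)=-R(X,Y)$, we get
\[
D^2c(X)(Y,JY)=\tfrac13\big(R(X,JY)Y+R(X,Y)JY\big).
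\]
The covariant Hessian of $X+c(X)$ is $D^2c-(\Id+Dc)\Gamma$. By \eqref{eq:normal}, its value on $(Y,J(X)Y)$ has no term linear in $X$.
\end{proof}

Finally we introduce the maps which will be lifted. The constant $\eps_0>0$ below depends only on $M$, and it will be fixed in the proofs of Propositions \ref{prop:lift} and \ref{prop:str}.

\begin{defn}[Regular and admissible maps]\label{def:adm}
A map $v:I\times\Omega\to M$ is \emph{regular} if $W(v)\in L^\infty_tL^1_x$ and $\d_xv,\d_tv\in L^\infty_tH^k_x$ for all $k$. Its \emph{defect} is the tangent field $f$ defined by
\begin{equation}\label{eq:defect}
\d_tv=JD_x\d_xv+Z(v)+f.
\end{equation}
It is \emph{admissible} on the compact interval $I$ if in addition $|I|\leq1$ and
\[
\|\d_xv\|_{L^4_{t,x}}^2+\int_Ib(t)\,dt\leq\eps_0,\qquad b(t):=\int_\Omega|\d_xv|^3+|\d_xv||Z(v)+f|\,dx.
\]
\end{defn}

\section{Regularization and Wave Function Lifting}\label{sect:lift}

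In this section $u$ is a finite energy weak solution on a compact interval, with $E(u(t))\leq E_0$. We approximate it by regular maps whose defect is of third order in the oscillation of $u$.

Let $\chi_r=\frac1{2r}\mathbf 1_{[-r,r]}$ and $\eta=\chi_{1/2}*\chi_{1/4}*\chi_{1/8}*\cdots$. This is a smooth probability density supported in $[-1,1]$, and $\eta_h=h^{-1}\eta(\cdot/h)$ satisfies $\eta_{2h}=\chi_h*\eta_h$. For $0<h\leq1$ we put $h_k=2^{-k}h$, $u^h=\eta_h*u$ and
\begin{gather*}
\omega_h(t,x)=\frac1h\diam u\big(t,[x-2h,x+2h]\big),\qquad\mu_h(t,x)=\frac1h\int_{x-2h}^{x+2h}|\d_yu|^2\,dy,\\
\Sigma_h(t,x)=\omega_h^2+\sum_{k\geq0}\frac{2^{-k}}h\int_{x-h}^{x+h}\omega_{h_k}^2\,dy.
\end{gather*}
Clearly $|\d_xu^h|\leq C\omega_h$ and $\omega_h^2\leq4\mu_h$. Hence, for every $t$ and $1\leq p\leq\infty$,
\begin{equation}\label{eq:triv}
\|\mu_h\|_{L^p_x}+\|\omega_h\|_{L^{2p}_x}^2\leq Ch^{\frac1p-1},\qquad\|\Sigma_h\|_{L^\infty_x}\leq Ch^{-1}.
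\end{equation}
Conversely, the oscillation is controlled by the derivatives of the mollifications at smaller scales.

\begin{lem}\label{lem:osc}
We have $\|\omega_h\|_{L^4_{t,x}}\leq C\sum_{k\geq0}2^{-3k/4}\|\d_xu^{h_k}\|_{L^4_{t,x}}$.
\end{lem}
\begin{proof}
Write $u=u^h+\sum_{k\geq1}(u^{h_k}-\chi_{h_k}*u^{h_k})$. The series converges uniformly, and its $k$-th term at the point $y$ is bounded by the integral of $|\d_xu^{h_k}|$ over $[y-h_k,y+h_k]$. By H\"older's inequality,
\[
h\,\omega_h(t,x)\leq C\sum_{k\geq0}h_k^{3/4}\|\d_xu^{h_k}(t)\|_{L^4(x-3h,x+3h)}.
\]
Taking the $L^4$ norm in $(t,x)$ produces a factor $h^{1/4}$ on the right and proves the claim.
\end{proof}

\begin{prop}[Regularization]\label{prop:reg}
There is $h_0=h_0(E_0)\in(0,1]$ such that for every $h\leq h_0$ there is a regular map $v=v^h$ satisfying, for all $(t,x)$,
\begin{equation}\label{eq:v}
|v-u|\leq Ch\omega_h,\qquad|\d_xv|\leq C\omega_h,\qquad|\d_xv-\d_xu^h|\leq Ch\omega_h^2,
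\end{equation}
and whose defect $f=f^h$ satisfies, for a.e. $t$,
\begin{equation}\label{eq:f}
h^{-1}|f|+|\d_xf|\leq C\big(\omega_h\Sigma_h+h\omega_h^2\mu_h+h\omega_h^2\big).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Construction.} We define $v(t,x)$ as the point $p$ near $u(t,x)$ such that
\begin{equation}\label{eq:mean}
\int\eta_h(x-y)F(p,u(t,y))\,dy=0.
\end{equation}
To see that this makes sense, fix $(t,x_0)$ and let $\sigma=h\omega_h(t,x_0)\leq Ch^{1/2}$. Take normal coordinates centered at $u(t,x_0)$. The coordinates $X(y)$ of $u(t,y)$ satisfy $|X(y)|\leq C\sigma$ for $|y-x_0|\leq2h$. By Lemma \ref{lem:F}(i), for $|x-x_0|<h$ equation \eqref{eq:mean} reads
\begin{equation}\label{eq:fix}
\xi=\eta_h*X(x)+\int\eta_h(x-y)\,O_3(\xi,X(y))\,dy,
\end{equation}
where $\xi$ denotes the coordinates of $p$. If $h_0$ is small, the right hand side is a contraction of a ball of small fixed radius, and its fixed point $\xi(x)$ satisfies $|\xi(x)|\leq C\sigma$. Thus $v$ is well defined.

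By \eqref{eq:G}, the left hand side of \eqref{eq:mean} and all its derivatives in $(x,p)$ are Lipschitz in $t$. By the implicit function theorem the same is true of $v$ and its derivatives in $x$. For a.e. $t$ we may differentiate \eqref{eq:mean} in time at every $x$.

\emph{Step 2. Three rules.} For a smooth function $\beta$ defined near $x_0$, write $\beta=\cO(c)$ if $|\d_x^k\beta(x_0)|\leq C_kh^{-k}c$ for all $k\geq0$. From now on $\omega_h,\mu_h,\Sigma_h$ are evaluated at $(t,x_0)$. Differentiating \eqref{eq:fix} repeatedly and absorbing the highest derivative of $\xi$, which appears on the right with a coefficient of size $\sigma^2$, we find $\xi=\cO(\sigma)$. We claim that
\begin{align}
\int\eta_h(x-y)\,O_j(\xi(x),X(y))\,dy&=\cO(\sigma^j),\label{eq:R1}\\
\int\eta_h(x-y)\,O_2(\xi(x),X(y))(\d_yX,\d_yX)\,dy&=\cO(\sigma^2\mu_h),\label{eq:R2}\\
\int\eta_h'(x-y)\,O_2(\xi(x),X(y))\,\d_yX\,dy&=\cO(\sigma\Sigma_h).\label{eq:R3}
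\end{align}
A derivative in $x$ which falls on the kernel costs $h^{-1}$. If it falls on $O_j$, it lowers the order of vanishing by at most one and produces a factor $\cO(\sigma/h)$. This proves \eqref{eq:R1} and \eqref{eq:R2}. It also reduces \eqref{eq:R3} to the inequality
\begin{equation}\label{eq:young}
\Big|\int_{x_0-h}^{x_0+h}\zeta(y)G(X(y))\,\d_yX\,dy\Big|\leq C\sigma h^2\Sigma_h,
\end{equation}
where $|\zeta|+h|\zeta'|\leq C$, and $|G|\leq C\sigma^2$, $|DG|\leq C\sigma$ on a ball of radius $C\sigma$ containing the values of $X$.

To prove \eqref{eq:young}, divide $[x_0-h,x_0+h]$ into $2^k$ intervals $Q$ of length $2h_k$. Let $s_k$ be the corresponding Riemann--Stieltjes sum, with $\zeta G(X)$ evaluated at the left endpoints. These sums converge to the integral, and $|s_0|\leq C\sigma^3$. If $o_Q$ is the oscillation of $X$ on $Q$, then
\[
|s_{k+1}-s_k|\leq C\sum_Q\big(2^{-k}\sigma^2+\sigma o_Q\big)o_Q\leq C2^{-k}\sigma^3+C\sigma\sum_Qo_Q^2.
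\]
Since $o_Q\leq Ch_k\omega_{h_k}(t,y)$ for all $y\in Q$, we have
\[
\sum_Qo_Q^2\leq Ch_k\int_{x_0-h}^{x_0+h}\omega_{h_k}^2\,dy.
\]
Summing over $k$ and recalling that $\sigma^2\leq h^2\Sigma_h$, we obtain \eqref{eq:young}.

From \eqref{eq:fix} and \eqref{eq:R1} we deduce
\begin{equation}\label{eq:xi}
\xi=\eta_h*X+\cO(\sigma^3).
\end{equation}
The embedding of $M$ in $\R^d$ is affine in the chart up to a term $O_2$, hence $v=u^h+\cO(\sigma^2)$. This proves \eqref{eq:v}.

\emph{Step 3. The defect.} We differentiate \eqref{eq:mean} in time and apply \eqref{eq:G} to the components of $F(p,\cdot)$. This gives
\begin{multline}\label{eq:dtmean}
-\Big(\int\eta_hD_\xi F\,dy\Big)\d_t\xi=\int\eta_h'\,D_XF\,J(X)\d_yX\,dy\\
-\int\eta_h\nabla_X^2F(\d_yX,J\d_yX)\,dy+\int\eta_hD_XF\,Z(X)\,dy,
\end{multline}
where the kernels are evaluated at $x-y$ and $F$ at $(\xi(x),X(y))$. By Lemma \ref{lem:F}(i) and \eqref{eq:R1}, the matrix multiplying $\d_t\xi$ is $\Id+\cO(\sigma^2)$.

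We treat the three terms on the right in turn. Since $D_XF\,J(X)=J_0+O_2$, by \eqref{eq:R3} and \eqref{eq:xi} the first one equals
\[
J_0\d_x^2(\eta_h*X)+\cO(\sigma\Sigma_h)=J_0\d_x^2\xi+\cO(\sigma\Sigma_h);
\]
here we used $\sigma^3h^{-2}\leq\sigma\Sigma_h$. By Lemma \ref{lem:F}(ii) the quadratic form in the second term has coefficients $O_2(\xi,X)$, so this term is $\cO(\sigma^2\mu_h)$. By \eqref{eq:R1} and \eqref{eq:xi} the third one is
\[
Z(0)+DZ(0)\,\eta_h*X+\cO(\sigma^2)=Z(\xi)+\cO(\sigma^2).
\]
Finally $\d_x^2\xi=\cO(\sigma h^{-2})$, and by \eqref{eq:normal}
\[
J(\xi)\big(\d_x^2\xi+\Gamma(\xi)(\d_x\xi,\d_x\xi)\big)=J_0\d_x^2\xi+\cO(\sigma^3h^{-2}).
\]
Altogether $f=\cO(\sigma\Sigma_h+\sigma^2\mu_h+\sigma^2)$, in the chart and therefore also as an $\R^d$-valued function. This contains \eqref{eq:f}.

Together with \eqref{eq:triv}, the same estimates bound $f$ and all the $x$-derivatives of $v$ and $f$ by multiples of $\omega_h\in L^\infty_tL^2_x$, with constants depending on $h$. Moreover, since $\sqrt W$ is Lipschitz,
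\begin{equation}\label{eq:Zv}
\|Z(v)\|_{L^2_x}\leq C\|\sqrt{W(v)}\|_{L^2_x}\leq C.
\end{equation}
Hence $v$ is regular.
\end{proof}

\begin{rem}
The cubic term in \eqref{eq:F} is essential. For the usual center of mass, the second term on the right of \eqref{eq:dtmean} would only be $\cO(\sigma\mu_h)$. This is too large, because $\mu_h$ contains the energy of all the scales below $h$.
\end{rem}

We now lift admissible maps. The wave function associated with $v$ is $\Theta^{-1}\d_xv$, where $\Theta$ is the frame constructed below.

\begin{prop}[Wave function lifting]\label{prop:lift}
Let $v$ be admissible on $I$. There are complex linear isometries $\Theta(t,x):\C^n\to T_{v(t,x)}M$, Lipschitz on $I\times\Omega$ and smooth in $x$, such that
\[
D_x\Theta=\Theta\,ia(t),\qquad D_t\Theta=\Theta\,V(t,x).
\]
The matrix $a(t)$ is Hermitian, has norm at most $1$, and vanishes if $\Omega=\R$. The matrix $V$ satisfies
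\begin{equation}\label{eq:V}
|V|\leq C\big(|\d_xv|^2+b(t)\big),
\end{equation}
with $C$ depending only on $M$.
\end{prop}

\begin{proof}
Choose a unitary frame along the curve $v(t,0)$ by solving the linear differential equation $D_t\Theta_0=\frac12R(\d_xv,J\d_xv)\Theta_0$. Extend it to all $x\in\R$ by $D_x\Theta_0=0$. Write $D_t\Theta_0=\Theta_0(K+B)$, where
\[
K=\tfrac12\Theta_0^{-1}R(\d_xv,J\d_xv)\Theta_0,\qquad B(t,0)=0.
\]
Commuting the derivatives we get $\d_x(K+B)=\Theta_0^{-1}R(\d_xv,\d_tv)\Theta_0$. By \eqref{eq:kahler},
\[
R(\d_xv,JD_x\d_xv)=\tfrac12D_x\big[R(\d_xv,J\d_xv)\big]-\tfrac12(\nabla_{\d_xv}R)(\d_xv,J\d_xv).
\]
Hence \eqref{eq:defect} gives $|\d_xB|\leq C(|\d_xv|^3+|\d_xv||Z(v)+f|)$. If $\Omega=\R$, it follows that $|B|\leq Cb(t)$, and we take $\Theta=\Theta_0$.

If $\Omega=\T$, then $|B|\leq Cb(t)$ for $0\leq x\leq2\pi$, and $\Theta_0(t,x+2\pi)=\Theta_0(t,x)H(t)$ for a unitary matrix $H(t)$. We differentiate this identity in time at $x=0$. Since $K(t,2\pi)=H^{-1}K(t,0)H$, the quadratic terms cancel and
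\[
H'(t)=H(t)B(t,2\pi).
\]
Thus $H$ varies by at most $C\eps_0$ on $I$. At a given time, the spectrum of $H^{-1}$ misses an open arc of length $2\pi/n$. If $\eps_0$ is small, it misses the middle half of that arc for all $t\in I$. We cut the logarithm along the ray through the midpoint, with arguments in $[-2\pi,2\pi]$. The holomorphic functional calculus then gives Hermitian matrices $a(t)$ with
\[
e^{2\pi ia(t)}=H(t)^{-1},\qquad|a|\leq1,\qquad|a'|\leq Cb(t).
\]
The frame $\Theta=\Theta_0e^{ixa(t)}$ is periodic and satisfies $D_x\Theta=\Theta\,ia$. For $0\leq x\leq2\pi$ the matrix $V=e^{-ixa}(K+B)e^{ixa}+e^{-ixa}\d_te^{ixa}$ obeys \eqref{eq:V}.
\end{proof}

\section{Dispersive estimates}\label{sect:disp}

On the circle the lifted equation contains the first order term $a(t)\d_x$. The matrices $a(t)$ need not commute, so this term cannot be removed by a translation. The next Lemma shows that it does not affect the $L^4$ estimate.

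\begin{lem}\label{lem:zyg}
Let $|I|\leq1$ and $t_0\in I$. Let $a(t)$ be measurable and Hermitian with $|a|\leq1$, and let $a=0$ if $\Omega=\R$. The solution $\psi:I\times\Omega\to\C^n$ of
\[
\d_t\psi-i(\d_x+ia(t))^2\psi=g
\]
satisfies $\|\psi\|_\cS\leq C(\|\psi(t_0)\|_{L^2}+\|g\|_\cN)$, with $C$ depending only on $n$.
\end{lem}

\begin{proof}
Assume first that $g=0$. The evolution is unitary, so only the $L^4$ norm has to be estimated. On $\R$ the claim follows from the Strichartz estimate $\|\psi\|_{L^8_tL^4_x}\leq C\|\psi(t_0)\|_{L^2}$ \cite{Tao} and H\"older's inequality.

On $\T$ we extend $a$ by zero outside $I$. By density we may assume that $\psi=\sum_kc_k(t)e^{ikx}$ is a finite sum. Then $c_k'=-i(k+a)^2c_k$, and $|c_k|$ is constant. The Fourier coefficients of $|\psi|^2$ are $\rho_m=\sum_kc_k^*c_{k+m}$, and
\[
\frac d{dt}\,c_k^*c_{k+m}=-i\,c_k^*\big(m(2k+m)+2ma\big)c_{k+m}.
\]
The point is that $a$ is multiplied by $m$ and not by $k$. Fix $m\neq0$, and set
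\[
\alpha_k=|c_k||c_{k+m}|,\qquad\beta_k(t)=e^{im(2k+m)t}c_k^*c_{k+m},\qquad G(t,s)=\sum_ke^{-2imkt}\beta_k(s).
\]
Then $|\beta_k|\leq\alpha_k$, $|\beta_k'|\leq2|m|\alpha_k$ and $|\rho_m(t)|=|G(t,t)|$. On an interval $I'$ of length $\pi/|m|$ we have
\[
|G(t,t)|^2\leq\frac2{|I'|}\int_{I'}|G(t,s)|^2\,ds+2|I'|\int_{I'}|\d_sG(t,s)|^2\,ds,\qquad t\in I'.
\]
The functions $e^{-2imkt}$ are orthogonal on $I'$. Integrating in $t$ we obtain $\int_{I'}|\rho_m|^2\,dt\leq C|I'|\sum_k\alpha_k^2$. Covering $I$ by such intervals,
\[
\int_I|\rho_m|^2\,dt\leq C\big(|I|+|m|^{-1}\big)\sum_k|c_k|^2|c_{k+m}|^2.
\]
We use this bound for $|m|>|I|^{-1/2}$, and the trivial one $|\rho_m|\leq\sum_k|c_k|^2$ for the other values of $m$. By Parseval's identity,
\[
\|\psi\|_{L^4_{t,x}}^4\leq C|I|^{1/2}\|\psi(t_0)\|_{L^2}^4.
\]

For $g\in L^1_tL^2_x$ the estimate now follows from Duhamel's formula and Minkowski's inequality. For $g\in L^{4/3}_{t,x}$, duality gives the $L^\infty_tL^2_x$ bound, and also the $L^4_{t,x}$ bound for the Duhamel integral extended over all of $I$. The Christ--Kiselev lemma \cite{CK} states that an integral operator in time which is bounded from $L^p$ to $L^q$, $p<q$, remains bounded when its kernel is restricted to $s<t$ or to $s>t$. Applying it with $p=4/3$ and $q=4$ completes the proof.
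\end{proof}

We transfer this estimate to fields along an admissible map. The term $D_xG_1$ will be needed in Section \ref{sect:uniq}.

\begin{prop}\label{prop:str}
Let $v$ be admissible on $I$ and $t_0\in I$. Let $\Phi\in L^\infty_tH^1_x\cap W^{1,\infty}_tH^{-1}_x$ be a tangent field along $v$ with $D_x\Phi\in\cS$, such that
\[
D_t\Phi-JD_x^2\Phi=G_0+D_xG_1
\]
for some tangent fields $G_0\in\cN$ and $G_1\in L^{4/3}_{t,x}$. Then, for every $\Lambda\geq\Lambda_0$,
\begin{equation}\label{eq:str}
\|\Phi\|_\cS\leq C\Big(\|\Phi(t_0)\|_{L^2}+\|G_0\|_\cN+\Lambda\|G_1\|_{L^{4/3}_{t,x}}+\Lambda^{-1}\|D_x\Phi\|_\cS\Big).
\end{equation}
The constants $\Lambda_0\geq1$ and $C$ depend only on $M$.
\end{prop}

\begin{proof}
Let $\Theta$ be given by Proposition \ref{prop:lift}, and write $\Phi=\Theta\psi$, $G_j=\Theta g_j$. Then
\[
\d_t\psi-i(\d_x+ia)^2\psi=-V\psi+g_0+(\d_x+ia)g_1.
\]
By \eqref{eq:V} and admissibility,
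\[
\|V\psi\|_\cN\leq C\|\d_xv\|_{L^4_{t,x}}^2\|\psi\|_{L^4_{t,x}}+C\|b\|_{L^1_t}\|\psi\|_{L^\infty_tL^2_x}\leq C\eps_0\|\psi\|_\cS.
\]
Let $P_{\leq\Lambda}$ be a smooth Fourier cutoff to frequencies at most $\Lambda$. It commutes with $a(t)$ and is bounded on every $L^p_x$, and $\d_xP_{\leq\Lambda}$ has norm at most $C\Lambda$. Lemma \ref{lem:zyg} gives
\[
\|P_{\leq\Lambda}\psi\|_\cS\leq C\Big(\|\psi(t_0)\|_{L^2}+\eps_0\|\psi\|_\cS+\|g_0\|_\cN+\Lambda\|g_1\|_{L^{4/3}_{t,x}}\Big).
\]
On the other hand,
\[
\|\psi-P_{\leq\Lambda}\psi\|_\cS\leq C\Lambda^{-1}\|\d_x\psi\|_\cS\leq C\Lambda^{-1}\big(\|D_x\Phi\|_\cS+\|\psi\|_\cS\big).
\]
Since $\|\psi\|_\cS$ is finite, we conclude by taking $\eps_0$ small and $\Lambda_0$ large.
\end{proof}

\section{Space-time bounds for the energy density}\label{sect:apri}

Let $u$ be as in Section \ref{sect:lift}. For a compact subinterval $I$ of its domain we set
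\[
A_I(h)=\|\omega_h\|_{L^4(I\times\Omega)}.
\]
Our goal is a bound for $A_I(h)$ which is uniform in $h$. We first show that a small bound improves itself.

\begin{lem}\label{lem:step}
There are $\eps_1\in(0,1]$ and $C_1$, depending on $E_0$, with the following property. If $h\leq h_0$, $|I|\leq\eps_1$ and
\begin{equation}\label{eq:hyp}
A_I(h_k)\leq\eps_12^{k/4}\qquad\textrm{for all }k\geq0,
\end{equation}
then $v^h$ is admissible on $I$, and
\begin{gather}
h^{-1}\|f^h\|_{L^{4/3}_{t,x}}+\|\d_xf^h\|_{L^{4/3}_{t,x}}\leq1,\label{eq:fbd}\\
\|\d_xv^h\|_\cS+|I|^{-1/8}\|\d_xu^h\|_{L^4_{t,x}}\leq C_1.\label{eq:vbd}
\end{gather}
\end{lem}

\begin{proof}
Write $v=v^h$ and $f=f^h$. By \eqref{eq:hyp},
\[
\|\Sigma_h\|_{L^2_{t,x}}\leq C\sum_{k\geq0}2^{-k}A_I(h_k)^2\leq C\eps_1^2.
\]
By \eqref{eq:f}, H\"older's inequality and \eqref{eq:triv}, the left hand side of \eqref{eq:fbd} is at most
\[
CA_I(h)\Big(\|\Sigma_h\|_{L^2_{t,x}}+hA_I(h)\|\mu_h\|_{L^4_{t,x}}+h\|\omega_h\|_{L^2_{t,x}}\Big)\leq C\eps_1.
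\]
Next, \eqref{eq:v} gives $\|\d_xv\|_{L^4_{t,x}}\leq C\eps_1$ and $\|\d_xv\|_{L^\infty_tL^2_x}\leq C$. Using also \eqref{eq:Zv},
\[
\int_Ib\,dt\leq C|I|^{1/2}\|\d_xv\|_{L^4_{t,x}}^2+C|I|+\|\d_xv\|_{L^4_{t,x}}\|f\|_{L^{4/3}_{t,x}}\leq C\eps_1.
\]
Thus for small $\eps_1$ the map $v$ is admissible and \eqref{eq:fbd} holds.

Since $D_t\d_xv=D_x\d_tv$, the field $\Phi=\d_xv$ solves
\[
D_t\Phi-JD_x^2\Phi=D_xZ(v)+D_xf.
\]
Here $|D_xZ(v)|\leq C|\d_xv|$ and $|D_xf|\leq|\d_xf|$, so the right hand side is bounded in $\cN$. We apply Proposition \ref{prop:str} with $G_1=0$ and let $\Lambda\to\infty$, which is allowed because $v$ is regular. This gives $\|\d_xv\|_\cS\leq C$. Finally, by \eqref{eq:v} and \eqref{eq:triv},
\begin{equation}\label{eq:vu}
\|\d_xv-\d_xu^h\|_{L^4_{t,x}}\leq Ch\|\omega_h\|_{L^8_{t,x}}^2\leq Ch^{1/4}|I|^{1/4},
\end{equation}
and \eqref{eq:vbd} follows.
\end{proof}

A continuity argument in time is not available, because \eqref{eq:hyp} involves all the scales below $h$. Instead we start from intervals of length $h^2$, on which the required bound is trivial, and we halve the exponent repeatedly.

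\begin{prop}\label{prop:boot}
There is $\tau_0=\tau_0(E_0)>0$ such that, whenever $|I|<\tau_0$, the hypotheses of Lemma \ref{lem:step} hold for every $h\leq h_0$, and
\begin{equation}\label{eq:L4}
\|\d_xu\|_{L^4(I\times\Omega)}\leq C|I|^{1/8}.
\end{equation}
\end{prop}

\begin{proof}
We will use the following observation. Suppose that a function $w$ satisfies $\|w\|_{L^4(I\times\Omega)}\leq L|I|^{1/8}$ whenever $|I|\leq\tau$. If $r\geq1$ and $|I|\leq r\tau$, then dividing $I$ into $\lceil r\rceil$ equal parts we get
\begin{equation}\label{eq:subdiv}
\|w\|_{L^4(I\times\Omega)}\leq2L\,(r|I|)^{1/8}.
\end{equation}

Let $L\geq1$ be a constant to be chosen, and let $\tau_0=(\eps_1/2L)^8$, so that $\tau_0\leq\eps_1$. For $0<\theta\leq2$ consider the statement
\[
(\mathrm P_\theta)\qquad A_I(h)\leq L|I|^{1/8}\quad\textrm{whenever }h\leq h_0\textrm{ and }|I|\leq\tau_0h^\theta.
\]
By \eqref{eq:triv} we have $A_I(h)\leq C_2|I|^{1/4}h^{-1/4}$. Therefore $(\mathrm P_2)$ holds if $L\geq C_2$.

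Assume $(\mathrm P_\theta)$, and let $h\leq h_0$ and $|I|\leq\tau_0h^{\theta/2}$. Then $|I|\leq r\tau_0h_k^\theta$ with $r=2^{k\theta}h^{-\theta/2}$, and \eqref{eq:subdiv} gives
\[
A_I(h_k)\leq2L\big(2^{k\theta}\tau_0\big)^{1/8}\leq\eps_12^{k/4}.
\]
Hence Lemma \ref{lem:step} applies, and we have proved that
\[
\|\d_xu^h\|_{L^4(I\times\Omega)}\leq C_1|I|^{1/8}\qquad\textrm{whenever }h\leq h_0\textrm{ and }|I|\leq\tau_0h^{\theta/2}.
\]
We use this at the scale $h_k$, together with \eqref{eq:subdiv} for $r=2^k$. For the same $h$ and $I$ we obtain $\|\d_xu^{h_k}\|_{L^4(I\times\Omega)}\leq2C_12^{k/8}|I|^{1/8}$. By Lemma \ref{lem:osc},
\[
A_I(h)\leq CC_1|I|^{1/8}\sum_{k\geq0}2^{-5k/8}=:C_3|I|^{1/8}.
\]
The constant $C_3$ does not depend on $L$ or $\theta$. With $L=\max(1,C_2,C_3)$ we conclude that $(\mathrm P_\theta)$ implies $(\mathrm P_{\theta/2})$.

Thus $(\mathrm P_\theta)$ holds for arbitrarily small $\theta$, with the same $L$ and $\tau_0$. If $|I|<\tau_0$, it follows that $A_I(h)\leq L|I|^{1/8}\leq\eps_1$ for every $h\leq h_0$. This gives \eqref{eq:hyp}. Since $|\d_xu^h|\leq C\omega_h$, letting $h\to0$ we get \eqref{eq:L4}.
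\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disp}]
We restrict $u$ to a compact interval, on which its energy is bounded. Let $I=[t_1,t_2]$ be a subinterval with $|I|<\tau_0$. By \eqref{eq:defect}, the regular map $v=v^h$ satisfies
\begin{equation}\label{eq:Ev}
E(v(t_2))-E(v(t_1))=\int_I\int_\Omega\d_xv\cdot\d_xf^h+\nabla W(v)\cdot f^h\,dxdt.
\end{equation}
Let $h\to0$. By \eqref{eq:fbd}, $f^h\to0$ strongly and $\d_xf^h\rightharpoonup0$ weakly in $L^{4/3}_{t,x}$. By \eqref{eq:L4} and \eqref{eq:vu}, $\d_xv^h\to\d_xu$ strongly in $L^4_{t,x}$. By \eqref{eq:Zv}, $\nabla W(v^h)$ is bounded in $L^4_{t,x}$. Hence the right hand side of \eqref{eq:Ev} tends to zero.

For each $t$, \eqref{eq:v} and \eqref{eq:triv} give $v^h(t)-u(t)\to0$ and $\d_xv^h(t)\to\d_xu(t)$ in $L^2$. Since $\sqrt W$ is Lipschitz, $E(v^h(t))\to E(u(t))$. Therefore the energy is conserved, and we may take $E_0$ equal to its value. Since $e^2\leq C(|\d_xu|^4+W(u))$, summing \eqref{eq:L4} over subintervals proves \eqref{eq:eL2}.
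\end{proof}

\section{Uniqueness}\label{sect:uniq}

We compare a weak solution with an admissible map in the $L^2$ norm. The equation for the difference loses one derivative, but only in a term which is quadratic in the difference. We compensate for this by choosing the parameter $\Lambda$ in \eqref{eq:str} according to the size of the difference.

\begin{prop}\label{prop:comp}
Let $u$ be a finite energy weak solution with energy at most $E_0$, and let $L>0$. There are $\tau_1,r_1,C>0$, depending on $E_0$ and $L$, with the following property. Let $t_0\in I$, $|I|\leq\tau_1$, and let $v$ be admissible on $I$ with defect $f$. If
\[
\|\d_xv\|_\cS\leq L,\qquad\|u-v\|_{L^\infty_tL^2_x}\leq r_1,
\]
then
\[
\|u-v\|_{L^\infty_tL^2_x}\leq C\big(\|u(t_0)-v(t_0)\|_{L^2}+\|f\|_\cN\big).
\]
\end{prop}

\begin{proof}
In this proof the constants may depend on $L$. We take $\tau_1<\tau_0$, so that by \eqref{eq:L4} the map $\bu=(v,u)$ into $M\times M$ satisfies $\|\d_x\bu\|_\cS\leq C$. By interpolation $\|u-v\|_{L^\infty_{t,x}}\leq Cr_1^{1/2}$. For small $r_1$, the field $\Phi=F(v,u)$ along $v$ therefore satisfies
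\[
C^{-1}|u-v|\leq|\Phi|\leq C|u-v|,\qquad|D_x\Phi|\leq C|\d_x\bu|.
\]
In particular $\Phi$ is bounded in $L^\infty_tH^1_x$, and $\|\Phi\|_\cS+\|D_x\Phi\|_\cS\leq C_4$.

Let $\mathbf Z=(Z(v),Z(u))$. We have $\d_t\bu=(J\oplus J)D_x\d_x\bu+\mathbf Z+(f,0)$, and by Lemma \ref{lem:chain}
\[
D_t\Phi=\nabla F(\d_t\bu),\qquad D_x^2\Phi=\nabla F(D_x\d_x\bu)+\nabla^2F(\d_x\bu,\d_x\bu)
\]
in $L^\infty_tH^{-1}_x$. The second derivatives of $\bu$ enter $D_t\Phi-JD_x^2\Phi$ only through $T(D_x\d_x\bu)$, with $T$ as in Lemma \ref{lem:F}. Hence $D_t\Phi-JD_x^2\Phi=G_0+D_xG_1$, where
\begin{align*}
G_1&=T(\d_x\bu),\\
G_0&=-(\nabla_{\d_x\bu}T)(\d_x\bu)-J\nabla^2F(\d_x\bu,\d_x\bu)+\nabla F(\mathbf Z)+\nabla F(f,0).
\end{align*}
The smooth section $\nabla F(Z(p),Z(y))$ vanishes on the diagonal. Thus Lemma \ref{lem:F}(iii) gives
\[
|G_1|\leq C|\Phi|^2|\d_x\bu|,\qquad|G_0|\leq C|\Phi|\big(1+|\d_x\bu|^2\big)+C|f|.
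\]
Set $\delta=\|\Phi\|_\cS$, which we may assume to be positive. By H\"older's inequality and Proposition \ref{prop:str}, for all $\Lambda\geq\Lambda_0$,
\[
\delta\leq C\big(\|\Phi(t_0)\|_{L^2}+\|f\|_\cN\big)+C_5\big(|I|^{3/8}\delta+\Lambda|I|^{3/8}\delta^2+\Lambda^{-1}\big).
\]
Choose $\Lambda=C_6/\delta$ with $C_6=\max(4C_5,\Lambda_0C_4)$, so that $\Lambda\geq\Lambda_0$. Then choose $\tau_1$ so that $C_5(1+C_6)\tau_1^{3/8}\leq1/4$. The last group of terms is at most $\delta/2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
By Theorem \ref{thm:disp} both solutions have energy at most $E_0$ at all times. Let $\tau_1,r_1$ be given by Proposition \ref{prop:comp} for $L=C_1$. By \eqref{eq:holder} there is $\tau_2\in(0,\tau_1]$ such that each solution moves by at most $r_1/8$ in $L^2$ during a time $\tau_2$. We claim that for every compact subinterval $I'\ni t_0$ of length at most $\tau_2$,
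\begin{equation}\label{eq:loclip}
\sup_{t\in I'}\|u_1(t)-u_2(t)\|_{L^2}\leq C\|u_1(t_0)-u_2(t_0)\|_{L^2}.
\end{equation}
This is clear if the norm on the right exceeds $r_1/2$. Otherwise, let $v^h$ be the regularization of $u_1$. By Proposition \ref{prop:boot} and Lemma \ref{lem:step}, it is admissible on $I'$ and satisfies $\|\d_xv^h\|_\cS\leq C_1$ and $\|f^h\|_\cN\leq h$. Moreover $\|v^h-u_1\|_{L^\infty_tL^2_x}\leq Ch$. For small $h$ we can apply Proposition \ref{prop:comp} to $u_2$ and $v^h$, and letting $h\to0$ we obtain \eqref{eq:loclip}. Iterating \eqref{eq:loclip} gives \eqref{eq:lip}.
\end{proof}

\section{Global Existence and Stability}\label{sect:glob}

For a general target, \eqref{eq:weak} contains a term which is quadratic in $\d_xu$. It causes no difficulty in weak limits, because it is normal to $M$.

\begin{lem}\label{lem:closure}
Let $u^\ell:I\times\Omega\to M$ converge locally uniformly to a map $u$ with bounded energy. Assume that
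\[
\d_tu^\ell=c^\ell+\nu^\ell+Z(u^\ell),
\]
where $c^\ell\to\d_x(\cJ(u)\d_xu)$ in distributions, $\nu^\ell$ is bounded in $L^\infty_tL^1_x$, and $P(u^\ell)\nu^\ell\to0$ in $L^\infty_tL^1_x$. Then $u$ is a finite energy weak solution.
\end{lem}

\begin{proof}
Along a subsequence, $\nu^\ell$ has a weak-$*$ limit $\nu$ in $L^\infty_tH^{-1}_x$, and
\[
\d_tu=\d_x(\cJ(u)\d_xu)+\nu+Z(u)\in L^\infty_tH^{-1}_x.
\]
For a test function $\varphi$ we have $P(u)\varphi\in L^1_tH^1_x$. By the local uniform convergence,
\[
\langle\nu,P(u)\varphi\rangle=\lim_{\ell\to\infty}\int\!\!\int\nu^\ell\cdot P(u^\ell)\varphi\,dxdt=0,
\]
that is, $P(u)\nu=0$. Lemma \ref{lem:chain} applied to $u=\Pi(u)$ gives $\d_tu=P(u)\d_tu$. Multiplying the limit equation by $P(u)$ and using \eqref{eq:kahler}, we find $\d_tu=\cJ(u)\d_x^2u+Z(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glob}]
\emph{Existence.} As in \cite{SSB}, we approximate by a spin chain. Let $\delta=2\pi/\ell$, and let $D^\pm$ be the forward and backward difference quotients of step $\delta$. Consider the system
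\[
u_j'=\cJ(u_j)\big(D^-D^+u_j-\nabla W(u_j)\big),\qquad u_j(0)=u_0(j\delta),
\]
with $j\in\Z$ or $j\in\Z/\ell\Z$. Its energy $\delta\sum_j\big(\frac12|D^+u_j|^2+W(u_j)\big)$ is initially at most $CE(u_0)$, because $\sqrt W$ is Lipschitz. After extending the coefficients smoothly to $\R^d$, we solve the system by Picard's theorem among square summable perturbations of the initial sequence. The points $u_j$ remain in $M$ since the vector field is tangent. The energy is conserved since $\cJ$ is skew-symmetric, and so the solution is global.

The equation can be written as
\[
u_j'=D^-\big(\cJ(u_j)D^+u_j\big)+\nu_j+Z(u_j),\qquad\nu_j=-\big(D^-\cJ(u_j)\big)D^-u_j.
\]
We have $|\nu_j|\leq C|D^-u_j|^2$ and $\delta|D^-u_j|\leq C\delta^{1/2}$. The vector $D^-u_j$ is tangent to $M$ at $u_j$ up to an error $C\delta|D^-u_j|^2$. Hence Taylor's formula and \eqref{eq:kahler} give
\[
|P(u_j)\nu_j|\leq C\delta|D^-u_j|^3\leq C\delta^{1/2}|D^-u_j|^2.
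\]
Let $u^\ell(t,x)=u_j(t)$ for $j\delta\leq x<(j+1)\delta$. Then $D^+u^\ell$ is bounded in $L^\infty_tL^2_x$ and $\d_tu^\ell$ is bounded in $L^\infty_tH^{-1}_x$. Mollifying in $x$ at the scale $|t-s|^{1/2}$ we deduce that
\[
|u^\ell(t,x)-u^\ell(s,y)|\leq C\big(|t-s|^{1/4}+|x-y|^{1/2}+\delta^{1/2}\big).
\]
A subsequence therefore converges locally uniformly to a map $u$ with $u(0)=u_0$. Moreover $D^+u^\ell\rightharpoonup\d_xu$ weakly-$*$ in $L^\infty_tL^2_x$, and $u$ has bounded energy by lower semicontinuity. By Lemma \ref{lem:closure}, $u$ is a weak solution. It is unique by Theorem \ref{thm:uniq}.

\emph{Stability.} Let $u_0^\ell\to u_0$ in $\cE$ and $t_\ell\to t$, and let $u^\ell,u$ be the corresponding solutions. By Theorem \ref{thm:disp} their energies are uniformly bounded. By \eqref{eq:holder}, every subsequence has a further subsequence which converges locally uniformly. We apply Lemma \ref{lem:closure} with $\nu^\ell=-\d_x(\cJ(u^\ell))\d_xu^\ell$, which is normal by \eqref{eq:kahler}. The limit is a weak solution with datum $u_0$, hence it is $u$. Thus $u^\ell(t_\ell)\to u(t)$ locally uniformly, and the functions $\d_xu^\ell(t_\ell)$ and $\sqrt{W(u^\ell(t_\ell))}$ converge weakly in $L^2$ to $\d_xu(t)$ and $\sqrt{W(u(t))}$. The convergence is strong, because
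\[
E(u^\ell(t_\ell))=E(u_0^\ell)\to E(u_0)=E(u(t)).
\]

\emph{Regularity.} As in \cite{AMZ}, we control two space derivatives through $\|\d_tu\|_{L^2}$. Let $\d_x^2u_0\in L^2$, and allow the constants to depend on $u_0$. For small $r$, the time independent map $v=\Pi(\eta_r*u_0)$ is regular. Both $\|\d_xv\|_{H^1}$ and the $L^2_x$ norm of its defect are bounded uniformly in $r$. Hence the hypotheses of Proposition \ref{prop:comp} hold on $[0,s]$ for all small $s$ and $r$, with $\|f\|_\cN\leq Cs$. Letting $r\to0$ we get $\|u(s)-u_0\|_{L^2}\leq Cs$. Applying \eqref{eq:lip} to $u(\cdot+s)$ and $u$, we deduce that $\d_tu\in L^\infty_{loc}(\R;L^2)$.

Locally uniformly in time, we then have
\[
P(u)\d_x^2u=-\cJ(u)(\d_tu-Z(u))\in L^2,\qquad\d_x^2u-P(u)\d_x^2u=\d_x(P(u))\d_xu\in L^1.
\]
Since $\d_xu\in L^2$, this implies that $\d_xu$ is bounded. The last term is then also in $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BF}]
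If $\gamma$ is a solution in the stated class, then $u=\d_x\gamma$ is a finite energy weak solution to \eqref{eq:LL} with $W=0$, and
\begin{equation}\label{eq:gamma}
\gamma(t)=\gamma_0+\int_0^tu\times\d_xu\,ds.
\end{equation}
Uniqueness thus follows from Theorem \ref{thm:uniq}. Conversely, let $u$ be given by Theorem \ref{thm:glob} with $u_0=\d_x\gamma_0$, and define $\gamma$ by \eqref{eq:gamma}. Then $\d_x\gamma=u$ by \eqref{eq:LL}, so $\gamma$ is continuous and solves \eqref{eq:BF}. We have $\int_\Omega\kappa^2\,dx=2E(u)$, and if $\Omega=\T$ the function $\gamma(t)-\gamma_0$ is periodic.
\end{proof}

\end{document}
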